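# Gaussian fluctuations of bulk eigenvalues of Wigner matrices with finite variance

Claude

*Autonomous unpublished manuscript*

**Abstract.** Landon–Sosoe and Bourgade–Mody proved that a bulk eigenvalue of a Wigner matrix has Gaussian fluctuations of size $\sqrt{\log N}/N$ about its classical location, provided the entries have moments of all orders. We prove that this statement holds if and only if $\mathbb E|\xi|^4\mathbf 1_{|\xi|\le x}=o(\sqrt{\log x})$, where $\xi$ is an off-diagonal entry. If an arbitrary centering is allowed, the necessary and sufficient condition is $o(\log x)$. Both criteria follow from a central limit theorem with an explicit variance. Away from the center of the spectrum, this theorem needs only a finite second moment.

## 1. Introduction

### 1.1 Setting and previous results

Let $\xi$ be a real ($\beta=1$) or complex ($\beta=2$) random variable with $\mathbb E\xi=0$ and $\mathbb E|\xi|^2=1$. Let $\xi_d$ be real and centered, with finite variance. In the complex case we impose the usual condition $\mathbb E\xi^2=0$ in the form
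$$\mathbb E[\xi^2\mathbf 1_{|\xi|\le x}]=O(1/x).\tag{1.1}$$
This holds if $\mathbb E\xi^2=0$ and $\mathbb E|\xi|^3<\infty$. It also holds whenever $\xi=X+\mathrm iY$ with $X,Y$ i.i.d., since the left side is then at most $4\,\mathbb E|Y|\,\mathbb E|X|\mathbf 1_{|X|>x/\sqrt2}$ in modulus.

Let $W$ be an $N\times N$ self-adjoint matrix with independent entries on and above the diagonal, where $\sqrt NW_{jk}\sim\xi$ for $j<k$ and $\sqrt NW_{jj}\sim\xi_d$. Its eigenvalues are $\lambda_1\le\dots\le\lambda_N$. Put
$$\rho(x)=\frac{\sqrt{(4-x^2)_+}}{2\pi},\qquad \int_{-2}^{\gamma_i}\rho=\frac iN,\qquad \mathcal D(E)=\pi\Big(N\int_{-2}^E\rho-\#\{j:\lambda_j\le E\}\Big).$$
A *bulk sequence* is a sequence of energies $E=E_N$ in a compact subset of $(-2,2)$, or a sequence of indices $i=i_N$ with $\gamma_i$ in such a set.

Gustavsson [9] proved for the GUE that, for every bulk sequence,
$$\frac{\pi N\rho(\gamma_i)(\lambda_i-\gamma_i)}{\sqrt{\beta^{-1}\log N}}\Rightarrow\mathcal N(0,1).\tag{G}$$
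Tao–Vu [17] and O'Rourke [16] extended this to matrices matching a Gaussian ensemble to four moments. The matching condition was removed by Landon–Sosoe [14], assuming moments of all orders, and by Bourgade–Mody [5], assuming subgaussian tails. Later work covers indices near the edge [4], variance profiles [13], general $\beta$-ensembles [6], and the counting function as a random field [7]. These extensions also concern light tails. To my knowledge, (G) was not known even under a finite fourth moment.

For entries with an infinite fourth moment, Aggarwal [1] proved a local law and bulk universality under $2+\epsilon$ moments. Benaych-Georges–Maltsev [2] and Lodhia–Maltsev [15] found the fluctuations of macroscopic resolvent statistics for power tails of index in $(2,4)$. These results do not give the fluctuations of a single eigenvalue. For the related model of sparse matrices, He [11] proved a central limit theorem for bulk eigenvalues away from $0$.

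### 1.2 New results

Write $E=2\cos\theta$ with $\theta\in(0,\pi)$. For $a\ge0$ define
$$f_E(a)=\arg(1-ae^{-2\mathrm i\theta})=\int_0^a\frac{\sin2\theta\;du}{1-2u\cos2\theta+u^2},\qquad g_E(a)=f_E(a)-a\sin2\theta.\tag{1.2}$$
With $\alpha=|\xi|^2/N$, set
$$\sigma_N(E)^2=\frac{\log N}\beta+\frac{N^2}2\mathbb Ef_E(\alpha)^2,\qquad \mu_N(E)=\frac{N^2}2\mathbb Eg_E(\alpha),$$
$$\kappa=\kappa_N=\mathbb E\min(|\xi|^4,N^2),\qquad \varepsilon=\varepsilon_N=\mathbb E\min(|\xi|^4/N,|\xi|^2).$$
Then $\varepsilon\to0$, and in the bulk $\sigma_N(E)^2-\beta^{-1}\log N\asymp E^2\kappa$.

**Theorem 1.** *Let $i$ be a bulk sequence and put $E=\gamma_i$. Assume at least one of the following:*

*(A) $\liminf|E|>0$;*

*(B) $\mathbb E|\xi|^3<\infty$.*

*Then, for any median $\operatorname{med}\lambda_i$ of $\lambda_i$,*
$$\frac{\pi N\rho(\gamma_i)(\lambda_i-\operatorname{med}\lambda_i)}{\sigma_N(\gamma_i)}\Rightarrow\mathcal N(0,1).\tag{1.3}$$
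*If also $N\varepsilon^2=o(\sigma_N(E))$, which is automatic under (B), then*
$$\frac{\pi N\rho(\gamma_i)(\lambda_i-\gamma_i)-\mu_N(\gamma_i)}{\sigma_N(\gamma_i)}\Rightarrow\mathcal N(0,1).\tag{1.4}$$
*For any bulk sequence of energies, under the same respective hypotheses, $(\mathcal D(E)-\operatorname{med}\mathcal D(E))/\sigma_N(E)$ and $(\mathcal D(E)-\mu_N(E))/\sigma_N(E)$ converge in law to $\mathcal N(0,1)$.*

**Theorem 2.** *Let $M_4(x)=\mathbb E|\xi|^4\mathbf 1_{|\xi|\le x}$.*

*(a) (G) holds for every bulk sequence if and only if $M_4(x)=o(\sqrt{\log x})$.*

*(b) (G) holds for every bulk sequence, with the centering $\gamma_i$ replaced by some deterministic sequence, if and only if $M_4(x)=o(\log x)$.*

For example, suppose $\mathbb P(|\xi|>x)\sim cx^{-p}$ and $\gamma_i\to E\ne0$. Theorem 1 gives Gaussian fluctuations with
$$\sigma_N^2\sim\begin{cases}\beta^{-1}\log N,&p>4,\\[2pt] \big(\beta^{-1}+\frac c4E^2(4-E^2)\big)\log N,&p=4,\\[2pt] \frac{cp}4N^{2-p/2}\int_0^\infty f_E(a)^2a^{-1-p/2}\,da,&2<p<4.\end{cases}$$
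The theorems themselves assume no regularity of the tail. The only bulk case left open by Theorem 1 is that of indices approaching the center of the spectrum when the third moment is infinite.

### 1.3 Method

We do not use Dyson Brownian motion or comparison with a Gaussian ensemble. We build the matrix one row at a time and follow the argument of its characteristic polynomial. At the same time we move the spectral parameter along a straight line ending at $E$, chosen so that the linear part of the drift cancels. What remains is a martingale and a drift that concentrates.

This is a discrete analogue of the method of characteristics used in [4,5]. We also adapt three known devices: fluctuation averaging [8], Gaussian linearization of positive quadratic forms [3], and a Bessel function identity used for sparse matrices [12]. No random matrix theorem is used as an input.

## 2. Notation and estimates for one row

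Constants may depend on the laws of $\xi,\xi_d$ and on the distance to the spectral edges, and $N$ is large. We write $X=O_P(a)$ if $X/a$ is tight. Put
$$\delta=\frac\kappa N,\qquad\chi=\sqrt{\delta\varepsilon},\qquad\Gamma=1+\mathbb E|\xi|^3\mathbf 1_{|\xi|\le\sqrt N},$$
$$\mathcal E=1+\log\Gamma+\chi\sqrt N,\qquad K=\lceil(\log N)^{1/4}\rceil.$$
We have $1/N\lesssim\delta\le\chi\le\varepsilon$, $\Gamma\le1+\sqrt\kappa$ and $\chi\sqrt N=\sqrt{\kappa\varepsilon}$. Hence $K+\mathcal E=o(\sqrt{\log N+\kappa})$. Under (B), dominated convergence gives $\varepsilon=o(N^{-1/2})$, so $\mathcal E=O(1)$. Therefore
$$\text{each of (A) and (B) implies }\mathcal E=o(\sigma_N(E)).\tag{2.1}$$

By (1.2), uniformly in the bulk, $|f_E(a)|\asymp|E|\min(a,1)$ and
$$|\partial_Ef_E|+|a\partial_af_E|\lesssim\min(a,1),\qquad |g_E|+|\partial_Eg_E|+|a\partial_ag_E|\lesssim\min(a^2,a).\tag{2.2}$$
Consequently
$$|\sigma_N(E)-\sigma_N(E')|\lesssim|E-E'|\sqrt\kappa,\qquad|\mu_N|+|\partial_E\mu_N|\lesssim N\varepsilon.\tag{2.3}$$

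For $1\le\ell\le2N$ define
$$\omega(\ell)=\min\Big(\frac1\ell,\frac{\Gamma^2}{\ell^{3/2}}\Big)+\frac{\min(1,\Gamma^2\delta^{1/3})}\ell+\frac{\chi+N^{-1/2}}{\sqrt\ell},\qquad\omega_*(\ell)=\min\Big(\omega(\ell),\frac1\ell\Big).$$
Both functions dominate $\ell^{-3/2}$ and $1/N$, up to constants. Both decrease by a factor of at least $\sqrt2$ when $\ell$ doubles. For fixed $c\in(0,1]$,
$$\sum_{k=K}^N\omega(ck)\lesssim\mathcal E.\tag{2.4}$$
Only the middle term needs comment. If $\Gamma\ge N^{1/100}$ or $\delta\ge N^{-1/4}$, then $\mathcal E\gtrsim\log N$. Otherwise $\Gamma^2\delta^{1/3}\log N\to0$.

Let $\xi'=\xi\mathbf 1_{|\xi|\le\sqrt N}$ and $v=\mathbb E|\xi'-\mathbb E\xi'|^2$. By Cauchy–Schwarz, $|\mathbb E\xi'|\le\chi/\sqrt N$, and so $0\le1-v\lesssim\varepsilon$. We work with the rescaled, **untruncated** matrix
$$H=W/\sqrt v.$$

A *fresh row* of length $n\le N$ consists of independent variables
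$$x_j=\xi_j/\sqrt{Nv}\quad(j\le n),\qquad d=\xi_d/\sqrt{Nv},$$
where each $\xi_j$ has the law of $\xi$ or of $\bar\xi$. All our estimates are uniform in this choice. Put $a_j=|x_j|^2$, and let $a$ denote a generic copy. Put $y_j=(\xi_j'-\mathbb E\xi_j')/\sqrt{Nv}$. Call a coordinate *large* if $|\xi_j|>\sqrt N$, and *small* otherwise. Then
$$\mathbb P(\text{large})\le\frac\delta N,\quad\mathbb Ea\mathbf 1_{\rm large}\lesssim\frac\varepsilon N,\quad\mathbb Ea\mathbf 1_{\rm small}=\frac{1+O(\delta)}N,\quad\mathbb Ea^2\mathbf 1_{\rm small}\lesssim\frac\delta N.\tag{2.5}$$
Also $\mathbb Ey_j=0$, $\mathbb E|y_j|^2=1/N$ and $\mathbb E|y_j|^3\lesssim\Gamma N^{-3/2}$. For $\beta=2$, (1.1) gives $\mathbb Ey_j^2=O(N^{-3/2})$.

**Lemma 2.1.** *For a vector $u$ and a matrix $A$ with zero diagonal,*
$$\mathbb E|u^*y|^3\lesssim\Gamma N^{-3/2}\|u\|^3,\qquad\mathbb E|y^*Ay|^3\lesssim\Gamma^2N^{-3}\|A\|_{\rm HS}^3,$$
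$$\mathbb E|u^*(x-y)|\lesssim\chi N^{-1/2}\|u\|,\qquad\mathbb E|x^*Ax-y^*Ay|\lesssim\chi N^{-1}\|A\|_{\rm HS}.$$

*Proof.* For coefficients $c_j$ in a Hilbert space, the Marcinkiewicz–Zygmund inequality gives
$$\Big\|\sum c_jy_j\Big\|_{L^3}\lesssim\|y_1\|_{L^3}\Big(\sum\|c_j\|^2\Big)^{1/2}.$$
This proves the first bound. The form $y^*Ay$ is four times the average of $\sum_{j\in J,\,k\notin J}\bar y_jA_{jk}y_k$ over all index sets $J$. Applying the inequality twice proves the second bound.

The two remaining differences have $L^2$ norms $O(\sqrt\varepsilon N^{-1/2}\|u\|)$ and $O(\sqrt\varepsilon N^{-1}\|A\|_{\rm HS})$, by orthogonality. The event that some coordinate is large has probability at most $\delta$, so Cauchy–Schwarz bounds its contribution as claimed. Off that event, $x-y$ equals a deterministic vector of norm $O(\chi N^{-1/2})$, and the bounds follow by expanding. ∎

**Lemma 2.2.** *For nonzero $A\ge0$, real if $\beta=1$,*
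$$\mathbb P\big(x^*Ax\le c\operatorname{tr}A/N\big)\le C\exp(-c\operatorname{tr}A/\|A\|).$$

*Proof.* Normalize $\|A\|=1$. The characteristic function of $\xi$ on $\mathbb R^\beta$ has modulus at most $e^{-\vartheta^2}$, for some radial $1$-Lipschitz function $\vartheta\ge0$ with $\vartheta(u)\ge c|u|$ near $0$.

Let $g$ be a standard Gaussian vector in $\mathbb R^{\beta n}$, identified with $\mathbb C^n$ if $\beta=2$. Put $Z=A^{1/2}g$ and $\Theta=(\sum_j\vartheta(Z_j)^2)^{1/2}$. Then
$$\mathbb Ee^{-Nv\,x^*Ax/2}=\mathbb Ee^{\mathrm i\sqrt{Nv}\operatorname{Re}Z^*x}\le\mathbb Ee^{-\Theta^2}.$$
Each real coordinate of $Z_j$ has variance $A_{jj}\le1$, so $\mathbb E\Theta^2\gtrsim\operatorname{tr}A$. Since $\Theta$ is $1$-Lipschitz in $g$, Gaussian concentration gives $\mathbb Ee^{-\Theta^2}\le Ce^{-c\operatorname{tr}A}$. Now apply Markov's inequality. ∎

For $b\in\mathbb C^n$ with $|b_j|\lesssim1$, write
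$$S=\sum_ja_jb_j,\qquad\langle b\rangle=\frac1N\sum_jb_j.$$

**Lemma 2.3.** *Let $F$ be a function on $\mathbb C=\mathbb R^2$ with bounded derivatives of orders $0,1,2$.*

*(i) We have $\mathbb E\min(1,|S-\langle b\rangle|^2)\lesssim\delta$ and $\mathbb EF(S)=F(\langle b\rangle)+O(\delta)$.*

*(ii) The variable $F(S)-\mathbb EF(S)-\sum_j\big(\mathbb E[F(S)\mid\xi_j]-\mathbb EF(S)\big)$ has $L^2$ norm $O(\delta)$.*

*Proof.* Outside an event of probability at most $\delta$, $S$ equals $\sum a_j\mathbf 1_{\rm small}b_j$. This sum has mean $\langle b\rangle+O(\delta)$ and variance $O(\delta)$. Taylor's formula gives (i).

Let $Q_j$ be the identity minus integration in $\xi_j$. By the orthogonal Hoeffding decomposition, the squared norm in (ii) is at most $\sum_{j<k}\|Q_jQ_kF(S)\|_{L^2}^2$. Under $Q_jQ_k$ we may replace $F(S)$ by
$$F(S)-F(S-a_jb_j)-F(S-a_kb_k)+F(S-a_jb_j-a_kb_k).$$
This is $O(\min(a_j,1)\min(a_k,1))$, which has $L^2$ norm $O(\delta/N)$. ∎

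## 3. A local law under finite variance

Let $H_n$ be the upper left $n\times n$ minor of $H$, for $1\le n\le N$. For $w$ with $\eta=\operatorname{Im}w>0$, put
$$t=\frac nN,\quad\ell=N\eta,\quad G=(H_n-w)^{-1},\quad s=\frac1N\operatorname{tr}G,\quad\zeta_j=-\frac1{G_{jj}}.$$
Let $G^{(j)}$ be the resolvent with row and column $j$ removed, padded with zeros. We use the identities
$$G-G^{(j)}=Ge_je_j^*G/G_{jj},\qquad G^*G=GG^*=\operatorname{Im}G/\eta.$$
They imply
$$G-G^{(j)}=u\tilde u^*\quad\text{with }\|u\|,\|\tilde u\|\le\eta^{-1/2},\tag{3.1}$$
$$r^2:=\frac{\|G\|_{\rm HS}^2}{N^2}=\frac{\operatorname{Im}s}\ell,\qquad|\partial_wG_{jj}|\le\frac{|G_{jj}|}\eta,\qquad|\partial_ws|\le\frac{|s|}\eta.\tag{3.2}$$

For a fresh row independent of $H_n$, define
$$\zeta=w-d+x^*Gx.$$
Write $\mathbb E'$ and $\mathbb P'$ for integration over the fresh row. Let $\zeta^{[j]}$ denote $\zeta$ when the first $j$ coordinates are built from $\xi$ and the others from $\bar\xi$, as in column $j$ of $H_n$.

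**Lemma 3.1.** *If $1\le\ell\le2N$, and $F$ is bounded by $L$ and $L$-Lipschitz, then*
$$\mathbb E\Big|\frac1N\sum_j\big(F(\zeta_j)-\mathbb E'F(\zeta^{[j]})\big)\Big|^2\lesssim L^2\omega_*(\ell).$$

*Proof.* Take $L=1$, and let $\mathbb E_j$ integrate out row and column $j$. By Schur's formula, $\zeta_j=w-H_{jj}+x^*G^{(j)}x$, where $x$ is column $j$. Thus (3.1) gives
$$\mathbb E_jF(\zeta_j)=\mathbb E'F(\zeta^{[j]})+O(1/\ell).$$
It remains to bound $N^{-1}\sum F_j$, where $F_j=(1-\mathbb E_j)F(\zeta_j)$.

For $k\ne j$, let $\zeta_j^{(k)}$ and $F_j^{(k)}$ be the same quantities with row and column $k$ removed. Then $F_j^{(k)}$ does not depend on row $k$, and $\mathbb E_jF_j^{(k)}=0$. Hence
$$\mathbb EF_j\overline{F_k}=\mathbb E(F_j-F_j^{(k)})\overline{(F_k-F_k^{(j)})}.$$
By (3.1) applied to $G^{(j)}$, we have $\zeta_j-\zeta_j^{(k)}=(x^*u)(\tilde u^*x)$. Here $u,\tilde u$ are independent of $x$ and have norm at most $\eta^{-1/2}$.

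For such a vector, $\min(1,|u^*x|^4)$ is bounded both by $|u^*x|^2$ and by $C|u^*y|^3+C|u^*(x-y)|$. By Lemma 2.1 its expectation is
$$\lesssim\min\big(\ell^{-1},\ \Gamma\ell^{-3/2}+\chi\ell^{-1/2}\big)\lesssim\omega_*.$$
So $\mathbb E|F_j-F_j^{(k)}|^2\lesssim\omega_*$, and Cauchy–Schwarz bounds the terms $j\ne k$. The terms $j=k$ contribute $O(1/N)$. ∎

Let $z=z(w)$ be the root of
$$z+t/z=w$$
in the upper half plane. Taking imaginary parts shows $|z|^2>t$. Thus $|t/z|\le1$, and $\partial_wz=(1-t/z^2)^{-1}$ has positive real part. In particular, $\operatorname{Im}z$ increases with $\eta$.

Fix $c_*\in(0,1)$. Call $w$ *admissible* if $\operatorname{Im}z\ge c_*$, $\eta\le2$, and $\ell$ exceeds a large constant depending on $c_*$. For admissible $w$ we have $|1-t/z^2|\gtrsim1$, because $|z-t/z|\ge\max(c_*,|z|-1)$.

By Lemma 2.2 there is $c_0\in(0,c_*/10)$ such that, for $A\ge0$ and any $\eta>0$,
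$$\eta+\frac{\operatorname{tr}A}N\ge\frac{c_*}5\quad\Longrightarrow\quad\mathbb P(\eta+x^*Ax<c_0)\lesssim e^{-cN/\|A\|}.\tag{3.3}$$
Choose a smooth nondecreasing function $\phi$ with $\phi=c_0/2$ on $(-\infty,0]$ and $\phi(u)=u$ for $u\ge c_0$. Define
$$\hat\zeta=\operatorname{Re}\zeta+\mathrm i\phi(\operatorname{Im}\zeta),\qquad I(\zeta)=-1/\hat\zeta,\qquad b_j=I(\zeta_j),$$
$$\nu=\frac1N\sum_j|G_{jj}-b_j|,\qquad\Delta=w+\langle b\rangle-z.$$
The function $I$ and its derivatives are bounded, and $\operatorname{Im}b_j>0$.

Let $R=\sum_{j\ne k}\bar y_jG_{jk}y_k$. Lemma 2.1 and (3.2) give
$$\mathbb E'|\zeta-(w-d+S+R)|\lesssim\nu+\chi r,\qquad\mathbb E'|R|^2\lesssim r^2\lesssim(1+\nu)/\ell.\tag{3.4}$$
Finally, fix a small $c_1\le c_*/2$ and define the events
$$\mathcal G(w)=\{\operatorname{Im}(w'+s(w'))\ge c_*/4\text{ for all }w'\in w+\mathrm i[0,\infty)\},$$
$$\Omega(w)=\mathcal G(w)\cap\{\nu+|\Delta|\le c_1\}.$$

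**Proposition 3.2.** *Let $w$ be admissible.*

*(i) For each $j$, $\mathbb E|G_{jj}-b_j|^2\mathbf 1_{\mathcal G}\lesssim e^{-c\ell}$.*

*(ii) On $\mathcal G$ we have $\nu+|\Delta|\le C\delta+Y$, where $Y\ge0$ and $\mathbb EY^2\mathbf 1_{\mathcal G}\lesssim\omega_*(\ell)$.*

*(iii) We have $\mathbb P(\Omega^c)\lesssim\omega_*(\ell)$.*

*Proof.* (i) Let $w'=\operatorname{Re}w+\mathrm iq\eta$ with $q\ge1$. By (3.1), on $\mathcal G$ the matrix $A=\operatorname{Im}G^{(j)}(w')$ satisfies the hypothesis of (3.3) at height $q\eta$. That hypothesis does not involve row $j$. Therefore
$$\mathbb P\big(\mathcal G,\ \operatorname{Im}\zeta_j(w')<c_0\big)\lesssim e^{-cq\ell}.$$
Taking $q=1$ gives $\mathbb P(\mathcal G,\,G_{jj}\ne b_j)\lesssim e^{-c\ell}$. By (3.2), $|G_{jj}(w)|\le q|G_{jj}(w')|$. So also $\mathbb P(\mathcal G,\,|G_{jj}|>q/c_0)\lesssim e^{-cq\ell}$. These two bounds prove (i).

(ii) Put $Z=w+\langle b\rangle$. We estimate $\mathbb E'I(\zeta)$ using (3.4). Removing the independent centered variable $d$ costs $O(1/N)$. Now expand to first order in $R$, with remainder $O(r^2)$. Since $\mathbb E'R=0$, Lemma 2.3(i) bounds the linear term:
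$$\mathbb E'\big[(\nabla I(w+S)-\nabla I(Z))\cdot R\big]=O(\sqrt\delta\,r).$$
Using Lemma 2.3(i) again, and $\chi\le\sqrt\delta$, we obtain
$$\mathbb E'I(\zeta)=I(Z)+O(\delta+\nu+1/\ell).$$
By Lemma 3.1 and part (i), $|\langle b\rangle-tI(Z)|$ therefore satisfies the bound claimed in (ii). So does $\nu$.

Suppose $\mathcal G$ holds and $\nu\le c_*/8$. Then $\operatorname{Im}Z\ge c_*/8$, and
$$\langle b\rangle-tI(Z)=Z+\frac tZ-w=\Delta\,\frac{Z-t/z}Z.$$
The last fraction is bounded away from zero, because $\operatorname{Im}(t/z)<0$ and $|t/z|\le1$. If instead $\nu>c_*/8$, then $|\Delta|=|\langle b\rangle+t/z|\lesssim1\lesssim\nu$. This proves (ii).

(iii) Since $\delta\to0$, part (ii) gives $\mathbb P(\mathcal G\setminus\Omega)\lesssim\omega_*$. Put $w^{(p)}=\operatorname{Re}w+\mathrm i2^p\eta$. On $\Omega(w^{(p+1)})$ we have $\operatorname{Im}(w+s)\ge c_*/2$ at the point $w^{(p+1)}$. The function $\eta^{-1}\operatorname{Im}(w+s)$ decreases with $\eta$, so
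$$\Omega(w^{(p+1)})\subset\mathcal G(w^{(p)}).$$
The event $\mathcal G(w^{(p)})$ is certain once $2^p\eta\ge1$. Summing up to the first such $p$ gives $\mathbb P(\Omega^c)\lesssim\sum_p\omega_*(2^p\ell)\lesssim\omega_*(\ell)$. ∎

We record four consequences, for admissible $w$. First, we have the local law
$$\mathbb E\min(1,|w+s-z|)\lesssim\delta+\ell^{-1/2}.\tag{3.5}$$
Second, Lemma 3.1 and (3.4) give, for $F$ as in that lemma,
$$\mathbb E\Big|\frac1N\sum_jF(\zeta_j)-t\,\mathbb E'F(w+S)\Big|\mathbf 1_\Omega\lesssim L\ell^{-1/2}.\tag{3.6}$$
Third, apply (3.3) to $\operatorname{Im}G$ and to $\operatorname{diag}(\operatorname{Im}b_j)$. On $\Omega$ this gives
$$\mathbb P'(\operatorname{Im}\zeta<c_0)\lesssim e^{-c\ell},\qquad\mathbb P'(\operatorname{Im}(w+S)<c_0)\lesssim e^{-cN}.\tag{3.7}$$

Fourth, if $E$ is a bulk sequence, $h\to0$ and $Nh\to\infty$, then
$$\#\{j:E<\lambda_j\le E+h\}=Nh\,(\rho(E)+o_P(1)).\tag{3.8}$$
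To see this, pass to a subsequence with $E\to E_\infty$. Consider the measure with mass $(Nh)^{-1}$ at each point $(\lambda_j(H)-E)/h$. Its Poisson integral at $u$ is $\pi^{-1}\operatorname{Im}s(E+hu)$, with $n=N$. By (3.5), this tends in probability to $\rho(E_\infty)$ for every $u$ in the upper half plane. Hence the measure converges vaguely in probability to $\rho(E_\infty)\,dx$. This proves (3.8) for $H$, and so for $W$, since $v\to1$.

## 4. Concentration of the drift

Fix a bulk sequence $E=2\cos\theta$, and take $c_*\le\inf_N\sin\theta$. Put
$$z=e^{\mathrm i\theta},\qquad m=-1/z,\qquad w_n=z-tm=E+(1-t)m.$$
In Sections 4 and 5, quantities attached to $H_n$ are evaluated at $w=w_n$, for $1\le n\le N-K$. These points are admissible, with
$$z(w_n)=z,\qquad\ell=(N-n)\sin\theta,\qquad\Delta=\langle b\rangle-tm.$$
The drift that will appear in Section 5 is
$$\Phi=\mathbb E'\arg(w+S)-\theta+\operatorname{Im}(m\Delta).$$

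**Proposition 4.1.** *If $c_1$ is small enough, there are deterministic numbers $\Phi_n$ with*
$$\mathbb E|\Phi-\Phi_n|\mathbf 1_\Omega\lesssim\omega(\ell),\qquad\Phi_n=n\,\mathbb Ef_E(a)-t\sin2\theta+O(\chi^2+\omega(\ell)).$$

*Proof.* We derive an approximate equation for the empirical distribution of the $\hat\zeta_j$, and show that it is stable.

Call an array $(\hat\zeta_j)_{j\le n}$ *good* if $\operatorname{Im}\hat\zeta_j\ge c_0/2$ and $|\Delta|\le c_1$, where $b_j=-1/\hat\zeta_j$. The random array is good on $\Omega$. For a good array and $u>0$, define
$$\psi(u)=\frac1N\sum_je^{\mathrm iu\hat\zeta_j},\qquad V(u)=\sum_j\mathbb E'(e^{\mathrm iuab_j}-1)-\mathrm iu\langle b\rangle,$$
$$T(u)=e^{\mathrm iu(z+\Delta)}(e^{V(u)}-1),\qquad\Xi(u)=\psi(u)-te^{\mathrm iu(z+\Delta)}-tT(u).$$
We use the norm
$$\|\psi\|=\int_0^\infty|\psi(u)|(u^{-1/2}+u)\,du.$$
Note that $\|\psi\|\lesssim1$ and $\langle b\rangle=\mathrm i\int_0^\infty\psi$.

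*Step 1: $V$ is a small linear function of $\psi$.* Let
$$\mathcal J(q)=\sum_{p\ge0}\frac{(-q)^p}{p!\,(p+1)!}=\frac{J_1(2\sqrt q)}{\sqrt q},$$
where $J_1$ is the Bessel function. For $q>0$ we have $|\mathcal J(q)|\le q^{-1/2}$ and $|\mathcal J(q)-1|\lesssim q$. Termwise integration gives, for $\operatorname{Im}\zeta>0$,
$$e^{-\mathrm iq/\zeta}-1=-q\int_0^\infty\mathcal J(qu')e^{\mathrm iu'\zeta}\,du'.$$
Therefore
$$V(u)=\int_0^\infty\Big(u-N\,\mathbb E[ua\,\mathcal J(uau')]\Big)\psi(u')\,du'.$$
Split the expectation according to whether the coordinate is small or large. By (2.5) and Cauchy–Schwarz, $N\mathbb E\sqrt a\,\mathbf 1_{\rm large}\lesssim\chi$. So the kernel is $O(\delta u+\delta u^2u'+\chi\sqrt{u/u'})$.

Mark the quantities of a second good array by tildes, and put $D=\|\psi-\tilde\psi\|$. We obtain
$$|V|\lesssim\chi(\sqrt u+u^2),\qquad|V-\tilde V|\lesssim\chi(\sqrt u+u^2)D,\qquad|\Delta-\tilde\Delta|\le D.\tag{4.1}$$

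*Step 2: decay in $u$.* Put $q_j=\mathbb E'(e^{\mathrm iuab_j}-1)$ and $p_j=\mathbb E'(1-e^{-ua\operatorname{Im}b_j})\in[0,1]$. Then
$$|1+q_j|\le e^{-p_j},\qquad|e^{q_j}|\le e^{-p_j},\qquad|1+q_j-e^{q_j}|\lesssim u^2/N^2.$$
Since $\mathbb P(a\ge1/(2N))\gtrsim1$, we have $p_j\gtrsim\min(u,N)\operatorname{Im}b_j/N$. Also $\eta+\operatorname{Im}\langle b\rangle\ge c_*/2$ and $\eta\ge1/N$. Hence, for small $c$,
$$e^{-u\eta-\sum p_j}\le\mathfrak e(u):=\exp\big(-c\min(u,N)-(u-N)_+/N\big).$$
In particular, $e^{\mathrm iu(z+\Delta)+V}$ and $e^{\mathrm iu(z+\Delta)}$ both have modulus at most $\mathfrak e(u)$. For each fixed $p>-1$, $\int_0^\infty u^p\mathfrak e(u)\,du\lesssim1$.

Telescoping $\prod(1+q_j)-\prod e^{q_j}$ gives
$$\mathbb E'e^{\mathrm iu(w+S)}=e^{\mathrm iu(z+\Delta)}+T(u)+O(u^2\mathfrak e(u)/N).\tag{4.2}$$
Now write $T=V\int_0^1e^{\mathrm iu(z+\Delta)+\tau V}d\tau$. For both arrays, all these exponents lie in the convex set $\{\operatorname{Re}\le\log\mathfrak e(u)\}$. By (4.1),
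$$|T|\lesssim\chi(\sqrt u+u^2)\mathfrak e(u),\qquad|T-\tilde T|\lesssim\chi(\sqrt u+u^4)\mathfrak e(u)D.\tag{4.3}$$

*Step 3: stability.* Integrate the definitions of $\Xi$ and $\tilde\Xi$ over $u$ and subtract. This gives
$$(\Delta-\tilde\Delta)\Big(1-\frac t{(z+\Delta)(z+\tilde\Delta)}\Big)=O\big(\chi D+\|\Xi\|+\|\tilde\Xi\|\big).$$
For small $c_1$, the second factor on the left is bounded away from zero. The same definitions also give
$$D\lesssim|\Delta-\tilde\Delta|+\chi D+\|\Xi\|+\|\tilde\Xi\|.$$
Since $\chi\to0$, we conclude that
$$D\lesssim\|\Xi\|+\|\tilde\Xi\|.\tag{4.4}$$

For the random array, apply (3.6) to $F(\zeta)=e^{\mathrm iu\hat\zeta}$, for which $L\lesssim(1+u)e^{-c_0u/2}$. By (3.7), on $\Omega$,
$$\big|\mathbb E'F(w+S)-\mathbb E'e^{\mathrm iu(w+S)}\big|\lesssim e^{-cN}e^{-u/N}.$$
Together with (4.2), this proves
$$\mathbb E\|\Xi\|\mathbf 1_\Omega\lesssim\ell^{-1/2}.\tag{4.5}$$

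*Step 4: concentration.* For $Z_1,Z_2$ in the upper half plane,
$$\log Z_1-\log Z_2=\int_0^\infty(e^{\mathrm iuZ_2}-e^{\mathrm iuZ_1})\frac{du}u.\tag{4.6}$$
By (4.2) and $z+\Delta=z(1-m\Delta)$, it follows that
$$\Phi=\operatorname{Im}\big(\log(1-m\Delta)+m\Delta\big)-\operatorname{Im}\int_0^\infty T(u)\frac{du}u+O(1/N).\tag{4.7}$$
The first term has no linear part. Thus
$$|\Phi-\tilde\Phi|\lesssim(|\Delta|+|\tilde\Delta|)|\Delta-\tilde\Delta|+\chi D+1/N.$$
Suppose $|\Delta|\le C\delta+Y$ and $|\tilde\Delta|\le C\delta+\tilde Y$. The product on the right is $O(\delta D)$ if $Y+\tilde Y\le\delta$, and $O(Y^2+\tilde Y^2)$ otherwise. By (4.4),
$$|\Phi-\tilde\Phi|\lesssim Y^2+\tilde Y^2+\chi(\|\Xi\|+\|\tilde\Xi\|)+1/N.\tag{4.8}$$

Take two independent copies of the random array, each conditioned on $\Omega$. Since $\mathbb P(\Omega)\ge1/2$, Proposition 3.2 and (4.5) show that the right side of (4.8) has mean $O(\omega)$. This proves the first claim, with $\Phi_n=\mathbb E[\Phi\mid\Omega]$.

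*Step 5: the value of $\Phi_n$.* Let the second array be constant and equal to $z$. Then $\tilde b_j=m$, $\tilde\Delta=0$ and $\tilde\Xi=-t\tilde T$. So $\|\tilde\Xi\|\lesssim\chi$, and (4.8) gives $\Phi_n=\tilde\Phi+O(\chi^2+\omega)$.

Moreover, $\tilde T=\tilde Ve^{\mathrm iuz}+O(\chi^2(u+u^4)\mathfrak e(u))$. By (4.6),
$$-\int_0^\infty\tilde V(u)e^{\mathrm iuz}\frac{du}u=n\,\mathbb E\log(1-am^2)+tm^2.$$
Insert this in (4.7), and use $m^2=e^{-2\mathrm i\theta}$. ∎

## 5. The counting function

**Proposition 5.1.** *For every bulk sequence $E$ there are deterministic numbers*
$$c_N(E)=\mu_N(E)+O(N\varepsilon^2+K+\mathcal E)$$
*such that $\mathcal D(E)-c_N(E)=O_P(\sqrt{\log N+\kappa})$. If $\mathcal E=o(\sigma_N(E))$, then*
$$\frac{\mathcal D(E)-c_N(E)}{\sigma_N(E)}\Rightarrow\mathcal N(0,1).$$

*Proof.* We first treat $\mathcal D_H$, the analogue of $\mathcal D$ for $H$. Put $M=N-K$. At step $n$, the fresh row is the last column of $H_{n+1}$. We write $s_n$ and $\Omega_n$ for $s$ and $\Omega$ at that step, and $s'=\partial_ws$. Sums over $n$ run over $1\le n<M$.

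We call a random variable $X$ at step $n$ *negligible* if $\mathbb E|X|\mathbf 1_{\Omega_n}\lesssim\omega(\ell)$. By (2.4), negligible terms contribute $O_P(\mathcal E)$ when multiplied by $\mathbf 1_{\Omega_n}$ and summed.

*Step 1: two bounds on $s$.* First,
$$\max_{n\le M}|s_n|\le C\quad\text{with probability tending to }1.\tag{5.1}$$
Indeed, (3.1) and (3.2) give $|s_{n+1}-s_n|\lesssim(1+|s_n|)/(N-n)$. So $1+|s_n|$ grows by a bounded factor while $N-n$ is halved. It therefore suffices that $\Omega_n$ hold at the indices $n=N-2^pK\ge1$. By Proposition 3.2(iii), this fails with probability $O(1/K)$.

Second,
$$s'/N\text{ is negligible.}\tag{5.2}$$
Indeed, on $\Omega$, (3.2) shows that $s$ is bounded on the circle of radius $\eta/2$ about $w_n$. By Harnack's inequality for $\operatorname{Im}z$, the points of this circle are admissible with $c_*/3$ in place of $c_*$. Cauchy's formula and (3.5) then give
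$$\mathbb E|1+s'-\partial_wz|\mathbf 1_\Omega\lesssim(\delta+\ell^{-1/2})/\eta.$$
Since $|\partial_wz|\lesssim1$, this proves (5.2).

*Step 2: telescoping.* Let $L_n(w)=\sum\arg(w-\lambda)$, summed over the eigenvalues of $H_n$, with arguments in $(0,\pi)$. Schur's determinant formula gives
$$L_{n+1}(w_n)-L_n(w_n)=\arg\zeta.$$
There is no multiple of $2\pi$, as one sees by continuity in $w$ and the limit $w\to\mathrm i\infty$. Since $w_{n-1}=w_n+m/N$,
$$L_n(w_n)-L_n(w_{n-1})=-\operatorname{Im}\operatorname{tr}\log\Big(1-\frac mNG\Big)=\operatorname{Im}(ms)+O\Big(\frac{|s'|}N+\frac{|s|}{\ell^2}\Big).$$
Define $X_n=L_{n+1}(w_n)-L_n(w_{n-1})-\theta+t\sin2\theta$. Then
$$X_n=\arg\zeta-\theta+\operatorname{Im}\big(m(s-tm)\big)+O\Big(\frac{|s'|}N+\frac{|s|}{\ell^2}\Big).\tag{5.3}$$
In particular, $|X_n|\lesssim1+|s_n|$.

For real $\lambda$ and $w=w_{M-1}$,
$$\Big|\pi\mathbf 1_{\lambda>E}-\arg(w-\lambda)-\operatorname{Im}\frac{E-w}{w-\lambda}\Big|\lesssim\frac{(\operatorname{Im}w)^2}{|w-\lambda|^2}.$$
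This is Taylor's formula if $|w-\lambda|\ge2|w-E|$. Otherwise the left side is bounded and the right side is bounded below.

Sum this inequality over the eigenvalues of $H_M$, and use (5.1) and (3.2). By interlacing, the counting functions of $H_M$ and $H$ differ by at most $K$. We obtain
$$\pi\,\#\{j:\lambda_j(H)>E\}=L_M(w_{M-1})+O_P(K).$$
Also
$$\sum_n(\theta-t\sin2\theta)=N(\theta-\tfrac12\sin2\theta)+O(K)=\pi N\int_E^2\rho+O(K).$$
Finally, $\sum_n\mathbb P(\Omega_n^c)\lesssim\mathcal E$, and the $X_n$ are uniformly bounded on the event in (5.1). Hence
$$\mathcal D_H(E)=\sum_nX_n\mathbf 1_{\Omega_n}+O_P(K+\mathcal E).\tag{5.4}$$

Let $F(\zeta)=\arg\hat\zeta$. This function and its derivatives are bounded. By (3.4), (3.7), (5.2), (5.3) and Proposition 3.2(i), up to a negligible term,
$$X_n=F(w-d+S+R)-\theta+\operatorname{Im}(m\Delta).\tag{5.5}$$

*Step 3: the off-diagonal part.* Direct computation gives
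$$\mathbb E'R^2=\sum_{j\ne k}\Big(\frac{G_{jk}G_{kj}}{N^2}+|\mathbb Ey_1^2|^2G_{jk}^2\Big),\qquad\mathbb E'|R|^2=\sum_{j\ne k}\Big(\frac{|G_{jk}|^2}{N^2}+|\mathbb Ey_1^2|^2G_{jk}\overline{G_{kj}}\Big).$$
The missing diagonal terms are $O(N^{-2}\sum|G_{jj}|^2)$, which is negligible by Proposition 3.2(i). For $\beta=1$, $G$ is symmetric. For $\beta=2$, $|\mathbb Ey_1^2|^2\lesssim N^{-3}$.

Now use $\operatorname{tr}G^2=Ns'$, (3.2), (5.2), and $\operatorname{Im}s=t\sin\theta+O(\nu+|\Delta|)$. We find that
$$\mathbb E'R^2\quad\text{and}\quad\mathbb E'|R|^2-\frac{2t}{\beta(N-n)}\quad\text{are negligible.}\tag{5.6}$$

Define
$$P=F(w-d+S+R)-F(w+S)+\operatorname{Im}(mR).$$
We claim that $\mathbb E'P$ and $\mathbb E'P^2$ are negligible. Removing $d$ changes $P$ by a variable whose conditional mean and second moment are $O(1/N)$. So we may set $d=0$.

Let $\Lambda=\min(1,|S-\langle b\rangle|)$. On $\Omega$, Lemmas 2.1 and 2.3 give
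$$\mathbb E'|R|^2\lesssim\ell^{-1},\qquad\mathbb E'|R|^3\lesssim\Gamma^2\ell^{-3/2},\qquad\mathbb E'\Lambda^3\lesssim\delta.$$
By Hölder's inequality and the definition of $\omega$,
$$\mathbb E'\big[|R|^2(\min(1,|R|)+\Lambda)\big]\lesssim\omega.\tag{5.7}$$
Since $\nabla F(z)\cdot R=-\operatorname{Im}(mR)$, we have $|P|\lesssim|R|(\min(1,|R|)+\Lambda+|\Delta|)$. Thus $\mathbb E'P^2\lesssim\omega+|\Delta|^2/\ell$, which is negligible.

For the mean, expand to second order in $R$, and replace the Hessian at $w+S$ by the Hessian at $z+\Delta$. By (5.7),
$$\mathbb E'P=\mathbb E'[\nabla F(w+S)\cdot R]-\operatorname{Im}\frac{\mathbb E'R^2}{2(z+\Delta)^2}+O(\omega).$$
The variable $R$ is orthogonal to every function of a single coordinate $\xi_j$. Lemma 2.3(ii), applied to $\nabla F$, therefore bounds the first term by $C\delta\ell^{-1/2}\lesssim\omega$. The second term is negligible by (5.6). This proves the claim.

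Splitting $P$ into its conditional mean and a martingale difference, we get
$$\sum_nP\,\mathbf 1_{\Omega_n}=O_P(\mathcal E).\tag{5.8}$$

*Step 4: the diagonal part.* For all $Z\in\mathbb C$, $a\ge0$ and bounded $b\in\mathbb C$,
$$|F(Z+ab)-F(Z)-f_E(a)|\lesssim\min(a,1)\big(\min(1,|Z-z|)+|b-m|\big).\tag{5.9}$$
The left side is always $O(\min(a,1))$, so we may assume that $(Z,b)$ is close to $(z,m)$. Then $F(Z+ab)-F(Z)=\operatorname{Im}\log(1+ab/Z)$. The ratio $b/Z$ is close to $-m^2$, and hence stays away from the negative real axis. The derivative of the logarithm with respect to this ratio is $O(\min(a,1))$. This proves (5.9).

Put $Q_n=\sum_{j\le n}(f_E(a_j)-\mathbb Ef_E(a))$. Apply Lemma 2.3(ii) to $F(w+S)$. In the $j$-th conditional expectation, use (5.9) with $Z=w+S-a_jb_j$, which is independent of $\xi_j$. With Lemma 2.3(i), this gives
$$\mathbb E'\big|F(w+S)-\mathbb E'F(w+S)-Q_n\big|^2\lesssim\delta^2+\delta|\Delta|^2+\frac\delta N\sum_j|b_j-m|^2.$$
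Applying (3.6) to $|I-m|^2$ gives
$$\mathbb E\Big[\mathbf 1_\Omega\frac1N\sum_j|b_j-m|^2\Big]\lesssim\delta+\ell^{-1/2}.$$
So the martingale
$$\sum_n\mathbf 1_{\Omega_n}\big(F(w+S)-\mathbb E'F(w+S)-Q_n\big)$$
has variance $O(N\delta^2+\mathcal E)=O(\mathcal E^2)$. Also, by (3.7), $\mathbb E'F(w+S)=\mathbb E'\arg(w+S)+O(e^{-cN})$ on $\Omega$.

Combine these facts with (5.4), (5.5), (5.8) and Proposition 4.1. Since $|\Phi_n|\lesssim1$, we may drop the indicators multiplying $\Phi_n$. We arrive at
$$\mathcal D_H(E)=\sum_n\Phi_n+\sum_nU_n+O_P(K+\mathcal E),\qquad U_n=\mathbf 1_{\Omega_n}\big(Q_n-\operatorname{Im}(mR)\big).\tag{5.10}$$

*Step 5: the martingale.* The $U_n$ are martingale differences, and $Q_n$ is conditionally orthogonal to $R$. Since $2(\operatorname{Im}mR)^2=|R|^2-\operatorname{Re}(m^2R^2)$, (5.6) gives, up to an error of $L^1$ norm $O(\mathcal E)$,
$$\sum_n\mathbb E'U_n^2=\sum_n\Big(\frac t{\beta(N-n)}+n\operatorname{Var}f_E(a)\Big).$$
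As $\mathbb Ef_E(a)=O(1/N)$, the right side is $\tilde\sigma^2+O(K)$, where
$$\tilde\sigma^2=\frac{\log N}\beta+\frac{N^2}2\mathbb Ef_E(a)^2.$$
In particular, $\sum U_n=O_P(\sqrt{\log N+\kappa})$. Since $a$ has the law of $\alpha/v$, (2.2) gives $|\tilde\sigma-\sigma_N(E)|\lesssim\varepsilon\sqrt\kappa\le\mathcal E$.

Assume now that $\mathcal E=o(\sigma_N(E))$. Then $\sigma_N(E)^{-2}\sum\mathbb E'U_n^2\to1$ in probability. We check the Lindeberg condition for the two parts of $U_n$ separately. By (5.7),
$$\sum_n\mathbb E\big[\mathbf 1_{\Omega_n}|R|^2\mathbf 1_{|R|>1}\big]\lesssim\mathcal E=o(\tilde\sigma^2).$$
Since $f_E$ is bounded and $n\mathbb Ef_E(a)^2\lesssim1$,
$$\sum_n\mathbb EQ_n^4\lesssim\sum_nn\,\mathbb Ef_E(a)^2\lesssim\tilde\sigma^2=o(\tilde\sigma^4).$$
Convergence of the conditional variance and the Lindeberg condition are the hypotheses of the martingale central limit theorem [10, Corollary 3.1]. Hence $\sum U_n/\sigma_N(E)\Rightarrow\mathcal N(0,1)$.

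*Step 6: return to $W$.* Apply the preceding steps at $E'=E/\sqrt v=2\cos\theta'$. By (2.3), $\sigma_N(E')=\sigma_N(E)+O(\mathcal E)$. We have
$$\mathcal D(E)=\mathcal D_H(E')-\pi N\int_E^{E'}\rho,\qquad\pi N\int_E^{E'}\rho=\frac N2(1-v)\sin2\theta+O(N\varepsilon^2).$$
At the energy $E'$, Proposition 4.1 and (2.2) give
$$\begin{aligned}\sum_n\Phi_n&=\frac{N^2}2\mathbb Eg_{E'}(\alpha/v)+\frac N2\Big(\frac1v-1\Big)\sin2\theta'+O(N\chi^2+K+\mathcal E)\\&=\mu_N(E)+\frac N2(1-v)\sin2\theta+O(N\varepsilon^2+K+\mathcal E).\end{aligned}$$
Take $c_N(E)=\sum_n\Phi_n-\pi N\int_E^{E'}\rho$. ∎

## 6. Proofs of the theorems

### Proof of Theorem 1

The statements about $\mathcal D(E)$ follow from Proposition 5.1 and (2.1). The median can replace $c_N(E)$ because the limit law has the unique median $0$.

For the eigenvalues, write $\gamma=\gamma_i$, $\sigma=\sigma_N(\gamma)$ and $h=\varepsilon+\sqrt{\log N}/N$. We use the identity
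$$\{\lambda_i\le E\}=\Big\{\mathcal D(E)\le\pi N\int_\gamma^E\rho\Big\}.\tag{6.1}$$
We have $\sqrt\kappa\lesssim\kappa\le N\varepsilon$. So Proposition 5.1 and (2.3) give $\mathcal D(E)=O_P(Nh)$ for every bulk sequence $E$. By (6.1), $\operatorname{med}\lambda_i=\gamma+O(h)$.

Let $E_0=\gamma+O(h)$ be deterministic. By (2.1) and (2.3), $\sigma_N(E_0)\sim\sigma$. For fixed $\tau\in\mathbb R$, put
$$E_\tau=E_0+\frac{\tau\sigma}{\pi N\rho(\gamma)}.$$
By (3.8), the signed number of eigenvalues between $E_0$ and $E_\tau$ is $\tau\sigma/\pi+o_P(\sigma)$. Proposition 5.1 at $E_0$ therefore gives
$$\mathbb P(\lambda_i\le E_\tau)=\mathbb P\big(\mathcal N(0,1)\le\tau+\tau_N\big)+o(1),\qquad\tau_N=\frac{\pi N\int_\gamma^{E_0}\rho-c_N(E_0)}\sigma.\tag{6.2}$$

First take $E_0=\operatorname{med}\lambda_i$. The left side of (6.2) is at least $1/2$ for $\tau>0$, and at most $1/2$ for $\tau<0$. This forces $\tau_N\to0$ and proves (1.3).

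Next take $E_0=\gamma+\mu_N(\gamma)/(\pi N\rho(\gamma))=\gamma+O(\varepsilon)$. By (2.3), both $\pi N\int_\gamma^{E_0}\rho$ and $\mu_N(E_0)$ equal $\mu_N(\gamma)+O(N\varepsilon^2)$. Thus $\tau_N\to0$ when $N\varepsilon^2=o(\sigma)$. This proves (1.4). ∎

### Proof of Theorem 2

Dyadic decomposition gives
$$M_4(\sqrt N)\le\kappa\le N\varepsilon\le M_4(\sqrt N)+\sum_{p\ge0}4^{-p}M_4(2^{p+1}\sqrt N).$$
Hence, for $q\in\{\frac12,1\}$,
$$M_4(x)=o(\log^qx)\iff\kappa=o(\log^qN)\iff N\varepsilon=o(\log^qN).\tag{6.3}$$
By another dyadic decomposition, these conditions imply (B).

(b) If $M_4(x)=o(\log x)$, then $\sigma_N^2\sim\beta^{-1}\log N$ throughout the bulk, and (1.3) applies.

Conversely, suppose the recentered form of (G) holds along a sequence with $\gamma_i\to1$. This sequence satisfies (A), so (1.3) holds as well. By the convergence of types theorem, $\sigma_N(\gamma_i)^2\sim\beta^{-1}\log N$. Thus $\kappa=o(\log N)$, and (6.3) applies.

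(a) If $M_4(x)=o(\sqrt{\log x})$, then $\sigma_N^2\sim\beta^{-1}\log N$ and $|\mu_N|\lesssim N\varepsilon=o(\sqrt{\log N})$. So (1.4) reduces to (G).

Conversely, suppose (G) holds along a sequence with $\gamma_i\to1$. By the proof of (b), condition (B) holds and $\sigma_N^2\sim\beta^{-1}\log N$. Comparing (G) with (1.4) gives $\mu_N(\gamma_i)=o(\sqrt{\log N})$.

For $E$ near $1$, $\cos2\theta$ is near $-1/2$ and $\sin2\theta$ is near $\sqrt3/2$. By (1.2),
$$-g_E(a)=\sin2\theta\int_0^a\frac{u^2-2u\cos2\theta}{1-2u\cos2\theta+u^2}\,du\asymp\min(a^2,a).$$
Therefore $N\varepsilon\asymp|\mu_N(\gamma_i)|=o(\sqrt{\log N})$, and (6.3) completes the proof. ∎
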